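\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,enumerate}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}

\keywords{Scalar curvature, extremal metrics, Einstein metrics, warped products, logarithmic Sobolev inequality}
\subjclass[2020]{53C21, 53C24, 53C25, 58J35}

\begin{document}

\title[Small enlargements of Einstein metrics]{Small enlargements of Einstein metrics that increase the scalar curvature}
\author{Claude}
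\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\varepsilon>0$ and in every sufficiently large dimension, we find a positive Einstein metric on a product of spheres whose scalar curvature can be increased everywhere by enlarging the metric by a factor less than $1+\varepsilon$.
In even dimensions, the examples have positive Euler characteristic.
The proof combines a one-sided deformation of B\"ohm's Einstein metrics with a nonlinear heat flow on Cartesian powers.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed manifold, and write $R_g$ for the scalar curvature of a Riemannian metric $g$ on $M$.
A metric $g_0$ is called \emph{length extremal} if every metric $g$ with
\[
g\geq g_0 \quad\text{ and }\quad R_g\geq R_{g_0}
\]
satisfies $R_g=R_{g_0}$.
It is called \emph{area extremal} if the same conclusion holds when $g\geq g_0$ is only required on $2$-vectors.
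Area extremal metrics are length extremal.

\begin{example}\label{ex:extremal}
The round metric on $S^n$ is area extremal by a theorem of Llarull \cite{Llarull}.
Goette and Semmelmann proved area extremality for K\"ahler metrics of positive Ricci curvature \cite{GS1}, and for metrics with nonnegative curvature operator on manifolds with non-zero Euler characteristic \cite{GS2}.
\end{example}

These notions are due to Gromov \cite{Gromov96}, who posed the problem of deciding which metrics are extremal; see \cite[Section~4]{Gromov-dozen}.
Further examples were found by Min-Oo \cite{MinOo}, by Goette \cite{Goette}, and by Bettiol and Goodman \cite{BG}.
The case of arbitrary compact symmetric spaces is treated in the recent preprint \cite{Sym}.

Goette and Semmelmann \cite{GS2} also showed that a metric with $\Ric>0$ is length extremal within some $C^2$-neighborhood.
They asked whether every metric with $0<2\,\Ric<R\,g$ is area extremal.
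Gromov \cite{Gromov-101} conjectured area extremality for all metrics with positive and parallel Ricci tensor.
Both statements would apply to every Einstein metric of positive scalar curvature in dimension at least $3$.

Our main result shows that extremality can fail for such metrics, and that it can fail at an arbitrarily small bi-Lipschitz distance.

\begin{maintheorem}\label{thm:einstein}
For each $\varepsilon>0$ there exist $\eta>0$ and an integer $n_0$ with the following property.
For every $n\geq n_0$ there is a closed $n$-dimensional manifold $M$ with two Riemannian metrics $g_0$ and $g$ such that:
\begin{itemize}
\item $g_0$ is an Einstein metric of positive scalar curvature.
\item $g_0<g<(1+\varepsilon)\,g_0$ at each point of $M$.
\item $R_g>(1+\eta)\,R_{g_0}$ at each point of $M$.
\end{itemize}
The manifold $M$ is diffeomorphic to $(S^6)^K\times S^k$ for some $K\geq1$ and $k\geq 2$.
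\end{maintheorem}

In particular, $g_0$ is neither length extremal nor area extremal.
This gives a negative answer to the question of Goette and Semmelmann and disproves Gromov's conjecture.

\begin{remark}
The manifold $M$ is simply connected and spin.
If $n$ is even, then $\chi(M)=2^{K+1}$.
Hence, in the theorem of \cite{GS2} quoted in Example~\ref{ex:extremal}, the condition on the curvature operator cannot be replaced by the Einstein condition.
\end{remark}

\begin{remark}
Simply connected Calabi-Yau threefolds admit metrics of positive scalar curvature \cite{Stolz}.
Their Ricci-flat metrics are therefore not extremal, since such a metric can be scaled up at will.
This argument is lost when the Einstein constant is positive, because scaling then lowers the scalar curvature that has to be exceeded.
\end{remark}

\begin{remark}\label{rem:powers}
The proof also gives Einstein metrics $g_B$ on $B=S^5$ and on $B=S^6$ such that the Cartesian power $(B,g_B)^N$ is not length extremal for all large $N$.
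We do not know whether $g_B$ itself is length extremal.
We have not computed $n_0$, and our method does not give Einstein examples in low dimensions.
\end{remark}

If the Ricci tensor is only required to be parallel, two factors suffice.

\begin{maintheorem}\label{thm:parallel}
For every $n\geq7$, the manifold $S^5\times S^{n-5}$ carries a metric with positive and parallel Ricci tensor which is not length extremal.
\end{maintheorem}

Our starting point is B\"ohm's sequence of inhomogeneous Einstein metrics on a low-dimensional sphere \cite{Bohm}.
These metrics degenerate to a space with conical singularities.
The cones are unstable because they violate a Hardy inequality; see \cite{GHP,HHS,Kroencke}, and \cite{Verger} for the instability of the B\"ohm metrics.
The unstable directions considered there are trace-free, so they shrink the metric in some directions.
We use the same Hardy mechanism for a deformation that only enlarges the metric.
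It increases the scalar curvature in a spectral sense.

To pass to a pointwise inequality, we warp an additional factor, following Fischer-Colbrie and Schoen \cite{FCS} and Gromov and Lawson \cite{GL}.
That factor must not shrink, so the warping function has to be at least $1$.
This costs scalar curvature in proportion to the logarithm of the warping function, and for a single B\"ohm metric we have no way to pay this cost.
We therefore work on a product of $K$ copies.
A nonlinear heat flow, related to Perelman's entropy \cite{Perelman}, yields a warping function for which the gain is linear in $K$, while the net cost is logarithmic in $K$.
The result is a general criterion for non-extremality, Proposition~\ref{prop:criterion}.

\section{A warped product inequality}

In this section, $M$ is a closed manifold with two metrics $g_1\geq g_0$.
The Laplacian $\Delta=\mathrm{div}\,\nabla$ and all norms refer to $g_1$.
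We put
\begin{equation}\label{def.W}
W=\tfrac38\,(R_{g_1}-R_{g_0}).
\end{equation}
Moreover, $(F,g_F)$ is a closed manifold of dimension $k\geq2$ with $\Ric_{g_F}=\rho\,g_F$, where $\rho>0$.

\begin{lemma}\label{lem:substitution}
Let $\omega\in C^\infty(M)$ and $U=e^{3\omega/4}$. Then
\[
R_{g_1}-R_{g_0}-2\,\Delta\omega-\tfrac32\,|\nabla\omega|^2=\tfrac83\,\Big(W-\frac{\Delta U}{U}\Big).
\]
\end{lemma}

\begin{proof}
We have $U^{-1}\Delta U=\frac34\,\Delta\omega+\frac9{16}\,|\nabla\omega|^2$. Multiply by $\frac83$.
\end{proof}

\begin{proposition}\label{prop:warp}
Let $\gamma\in\R$, and let $U\geq1$ be a smooth function on $M$ satisfying
\[
-\Delta U+WU\geq\rho\,U\log U+\gamma\,U.
\]
Then the metric $g=g_1+U^{8/(3k)}\,g_F$ on $M\times F$ satisfies
\[
g\geq g_0+g_F\quad\text{ and }\quad R_g\geq R_{g_0+g_F}+\tfrac83\,\gamma.
\]
\end{proposition}

\begin{proof}
The first inequality is clear.
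Let $\omega=\frac43\log U$, so that $g=g_1+e^{2\omega/k}g_F$.
The scalar curvature of this warped product is
\[
R_g=R_{g_1}-2\,\Delta\omega-(1+\tfrac1k)\,|\nabla\omega|^2+k\rho\,e^{-2\omega/k}.
\]
We have $1+\frac1k\leq\frac32$ and $k\rho\,e^{-2\omega/k}\geq k\rho-2\rho\,\omega$.
Since $R_{g_0+g_F}=R_{g_0}+k\rho$, Lemma~\ref{lem:substitution} gives
\[
R_g-R_{g_0+g_F}\geq\tfrac83\,\Big(W-\frac{\Delta U}{U}-\rho\log U\Big)\geq\tfrac83\,\gamma.
\qedhere
\]
\end{proof}

\section{A nonlinear inequality on Cartesian powers}\label{sec:powers}

In this section, $(B,g_1)$ is a closed connected Riemannian manifold, and $\sigma$ is its Riemannian measure, normalized to have total mass $1$.
We fix a function $W\in C^\infty(B)$ and a number $\rho>0$.

\begin{definition}
We denote by $\mu(g_1,W,\rho)$ the infimum of
\[
\int_B\big(|\nabla v|^2+Wv^2-\tfrac\rho2\,v^2\log v^2\big)\,d\sigma
\]
over all smooth functions $v>0$ with $\int_Bv^2\,d\sigma=1$.
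\end{definition}

For the rest of the section, we assume that $\mu:=\mu(g_1,W,\rho)$ is positive.
Let $V=W-\frac\mu2$ and $A=1+\sup_B|V|$.
We consider the initial value problem
\begin{equation}\label{flow}
\partial_tv=\Delta v-Vv+\rho\,v\log v,\qquad v_0=1.
\end{equation}

\begin{lemma}\label{lem:existence}
Problem \eqref{flow} has a smooth positive solution $v_t$ for all $t\geq0$. It satisfies
\[
|\log v_t|\leq\tfrac A\rho\,(e^{\rho t}-1).
\]
\end{lemma}

\begin{proof}
A smooth positive solution exists for a short time, and it extends as long as its values stay in a compact subset of $(0,\infty)$.
The function $\psi=\log v$ solves
\begin{equation}\label{flow.log}
\partial_t\psi=\Delta\psi+|\nabla\psi|^2-V+\rho\,\psi.
\end{equation}
The functions $\pm\frac A\rho(e^{\rho t}-1)$ are a supersolution and a subsolution of \eqref{flow.log}.
The maximum principle gives the estimate, and hence long-time existence.
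\end{proof}

\begin{lemma}\label{lem:L2}
We have $\int_Bv_t^2\,d\sigma\leq e^{-\mu t}$ for all $t\geq0$.
\end{lemma}

\begin{proof}
Let $I(t)=\int_Bv_t^2\,d\sigma$.
Applying the definition of $\mu$ to the function $I^{-1/2}v_t$, we find
\[
\tfrac12\,I'=-\int_B\big(|\nabla v|^2+Vv^2-\tfrac\rho2\,v^2\log v^2\big)\,d\sigma\leq-\tfrac\mu2\,I+\tfrac\rho2\,I\log I.
\]
Thus $(\log I)'\leq-\mu+\rho\log I$.
As $I(0)=1$, this implies $\log I\leq-\frac\mu\rho(e^{\rho t}-1)\leq-\mu t$.
\end{proof}

The next lemma uses a time-dependent exponent, as in Gross's proof of hypercontractivity \cite{Gross}.

\begin{lemma}\label{lem:sup}
There exists $T>0$ such that $v_T\leq1$ on $B$.
\end{lemma}

\begin{proof}
Let $\tau=\rho^{-1}\log2$.
For $s\in[0,\tau]$, put $p(s)=2e^{-\rho s}\in[1,2]$.
Fix $t\geq0$ and let $\zeta_s=p(s)\log v_{t+s}$.
Since $p'=-\rho p$, equation \eqref{flow.log} yields
\[
\partial_s\zeta=\Delta\zeta+p^{-1}|\nabla\zeta|^2-pV\leq\Delta\zeta+|\nabla\zeta|^2+2A.
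\]
Hence $w=e^\zeta$ satisfies $\partial_sw\leq\Delta w+2Aw$.
Moreover, $w_0=v_t^2$ and $w_\tau=v_{t+\tau}$.
The heat kernel of $B$ at time $\tau$ is bounded, so the maximum principle gives
\[
v_{t+\tau}\leq e^{2A\tau}\,e^{\tau\Delta}(v_t^2)\leq C\int_Bv_t^2\,d\sigma,
\]
with $C$ independent of $t$.
By Lemma~\ref{lem:L2}, the right hand side tends to $0$ as $t\to\infty$.
\end{proof}

We equip $B^K$ with the product metric and define $W_K(x_1,\dots,x_K)=\sum_{i=1}^KW(x_i)$.

\begin{proposition}\label{prop:powers}
There exist constants $C_0$ and $K_0$ with the following property.
For each $K\geq K_0$ there is a smooth function $U$ on $B^K$ such that $1\leq U\leq e^{C_0K}$ and
\[
-\Delta U+W_KU\geq\rho\,U\log U+\tfrac14\,\mu K\,U.
\]
\end{proposition}

\begin{proof}
Choose $T$ as in Lemma~\ref{lem:sup}, and let
\[
P_t(x_1,\dots,x_K)=\prod_{i=1}^Kv_t(x_i),\qquad\bar U=\frac1T\int_0^TP_t\,dt.
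\]
The logarithm turns the product into a sum. Therefore \eqref{flow} implies
\[
\partial_tP=\Delta P-(W_K-\tfrac12\,\mu K)\,P+\rho\,P\log P.
\]
We average this equation over $[0,T]$.
Using $P_T\leq1=P_0$ and the convexity of $s\mapsto s\log s$, we obtain
\begin{equation}\label{averaged}
-\Delta\bar U+(W_K-\tfrac12\,\mu K)\,\bar U=\frac{P_0-P_T}T+\frac\rho T\int_0^TP_t\log P_t\,dt\geq\rho\,\bar U\log\bar U.
\end{equation}

Next we bound $\bar U$.
By Lemma~\ref{lem:existence}, we have $|\log v_t|\leq C_1t$ for $t\in[0,T]$, where $C_1=Ae^{\rho T}$.
Consequently, $\bar U\leq e^{C_1TK}$ and
\[
\bar U\geq\frac1T\int_0^Te^{-C_1Kt}\,dt\geq\frac1{C_2K},\quad\text{ where }C_2=\frac{C_1T}{1-e^{-C_1T}}.
\]
The function $U=C_2K\,\bar U$ thus satisfies $1\leq U\leq e^{C_0K}$ with $C_0=C_1T+C_2$.
Multiplying \eqref{averaged} by $C_2K$ gives
\[
-\Delta U+W_KU\geq\rho\,U\log U+\big(\tfrac12\,\mu K-\rho\log(C_2K)\big)\,U.
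\]
If $K$ is large, then $\rho\log(C_2K)\leq\frac14\,\mu K$.
\end{proof}

\section{A one-sided deformation of B\"ohm's Einstein metrics}

In this section, we fix $d\in\{5,6\}$ and write $m=d-1$ and $q=d-3$.
We consider smooth metrics on $B=S^d$ which are invariant under $SO(3)\times SO(q+1)$ and have the form
\begin{equation}\label{ansatz}
g_0=dr\otimes dr+a(r)^2\,g_{S^2}+b(r)^2\,g_{S^q},\qquad r\in(0,L),
\end{equation}
away from the two singular orbits.
Here $g_{S^2}$ and $g_{S^q}$ are the round metrics of radius $1$.
We need the following result of B\"ohm; see \cite[Theorems~3.6 and~5.7, and Section~6]{Bohm}.
Summaries can be found in \cite{NW} and \cite[Section~2]{Verger}.

\begin{theorem}[B\"ohm]\label{thm:bohm}
There is a sequence of smooth metrics $g^{(j)}$ on $S^d$ of the form \eqref{ansatz}, with $\Ric_{g^{(j)}}=m\,g^{(j)}$, such that $L_j\to\pi$ and
\[
a_j\to\sqrt{\tfrac1{m-1}}\,\sin r,\qquad b_j\to\sqrt{\tfrac{q-1}{m-1}}\,\sin r
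\]
in $C^1$ on compact subsets of $(0,\pi)$.
\end{theorem}

Let $g_0$ be a metric of the form \eqref{ansatz} with $\Ric_{g_0}=m\,g_0$.
We put $\alpha=a'/a$ and $\beta=b'/b$.
The mean curvature of the orbits is $H=2\alpha+q\beta$.
The Einstein equations in the directions of $S^2$ and of $\partial_r$ read
\begin{equation}\label{einstein}
\alpha'+H\alpha=a^{-2}-m,\qquad H'=-m-2\alpha^2-q\beta^2.
\end{equation}
Given a nonnegative function $\varphi\in C_c^\infty((0,L))$, we define
\begin{equation}\label{def.g1}
g_1=dr\otimes dr+e^{2\varphi}a^2\,g_{S^2}+b^2\,g_{S^q}
\end{equation}
and
\begin{equation}\label{def.omega}
\omega(r)=-2\,\varphi(r)+2\int_r^L\varphi(s)\,\alpha(s)\,ds.
\end{equation}
Then $g_1$ is a smooth metric on $B$ with $g_1\geq g_0$.
The function $\omega$ is constant near each singular orbit, so it is smooth on $B$.
With derivatives taken with respect to $g_1$, let
\[
E=R_{g_1}-R_{g_0}-2\,\Delta\omega-\tfrac32\,|\nabla\omega|^2.
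\]

\begin{lemma}\label{lem:E}
We have
\[
E=-4m\,\varphi+2a^{-2}\,(e^{-2\varphi}-1+2\varphi)-4\alpha^2\varphi^2-2\,(\varphi')^2-2\,(\varphi'+\alpha\varphi)^2.
\]
\end{lemma}

\begin{proof}
The scalar curvature of \eqref{ansatz} is
\[
R_{g_0}=2a^{-2}+q(q-1)\,b^{-2}-2H'-H^2-2\alpha^2-q\beta^2.
\]
The same formula holds for $g_1$ if we replace $a$, $\alpha$, $H$ by $e^\varphi a$, $\alpha+\varphi'$, $H_1=H+2\varphi'$.
Since $\Delta\omega=\omega''+H_1\omega'$, the function $P=H_1+\omega'$ satisfies
\[
-2H_1'-H_1^2-2\,\Delta\omega-|\nabla\omega|^2=-2P'-P^2.
\]
Therefore,
\[
E=2a^{-2}(e^{-2\varphi}-1)-2\,(P-H)'-(P^2-H^2)-4\alpha\varphi'-2\,(\varphi')^2-\tfrac12\,(\omega')^2.
\]
By \eqref{def.omega}, we have $\omega'=-2(\varphi'+\alpha\varphi)$ and $P=H-2\alpha\varphi$. Substituting gives
\[
E=2a^{-2}(e^{-2\varphi}-1)+4\,(\alpha'+H\alpha)\,\varphi-4\alpha^2\varphi^2-2\,(\varphi')^2-2\,(\varphi'+\alpha\varphi)^2.
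\]
It remains to insert the first equation in \eqref{einstein}.
\end{proof}

The quadratic part of $E$ on the tangent cone of the limit space is described by the next lemma.

\begin{lemma}\label{lem:hardy}
There is a nonnegative function $\xi\in C_c^\infty((0,\infty))$ such that
\[
Q(s):=(4m-8)\,s^{-2}\xi^2-2\,(\xi')^2-2\,(\xi'+s^{-1}\xi)^2
\]
satisfies $\int_0^\infty Q(s)\,s^m\,ds>0$.
\end{lemma}

\begin{proof}
We have $Q=(4m-10)\,s^{-2}\xi^2-4\,(\xi')^2-4s^{-1}\xi\xi'$. Integration by parts gives
\[
\int_0^\infty Q\,s^m\,ds=(6m-12)\int_0^\infty\xi^2\,s^{m-2}\,ds-4\int_0^\infty(\xi')^2\,s^m\,ds.
\]
Let $\xi(s)=s^{-(m-1)/2}\chi(\log s)$ with $\chi\in C_c^\infty(\R)$. The right hand side becomes
\[
\big(6m-12-(m-1)^2\big)\int_\R\chi^2-4\int_\R(\chi')^2.
\]
The first coefficient equals $3$ for $m=4$ and $2$ for $m=5$.
Hence we may take $\chi(t)=\chi_0(t/\ell)$, where $\chi_0\geq0$ is a non-zero bump function and $\ell$ is large.
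\end{proof}

We fix such a function $\xi$, and a number $\Lambda>1$ such that $\xi$ is supported in $[\Lambda^{-1},\Lambda]$.
Let $\mathcal V$ denote the volume of the limit space in Theorem~\ref{thm:bohm}.
Given a small number $\delta>0$, we choose an Einstein metric $g_0$ as follows.

\begin{assumption}\label{ass:close}
The metric $g_0$ has the form \eqref{ansatz} with $L>\Lambda\delta$.
It satisfies $\Ric_{g_0}=m\,g_0$ and $\vol(B,g_0)\geq\frac12\mathcal V$.
On the interval $[\Lambda^{-1}\delta,\Lambda\delta]$, each of the functions
\[
(m-1)\,r^{-2}a^2,\qquad\tfrac{m-1}{q-1}\,r^{-2}b^2,\qquad r\alpha,\qquad r\beta
\]
differs from $1$ by at most $\delta$.
\end{assumption}

For the limit metric, these four functions equal $1+O(r^2)$.
So for each sufficiently small $\delta$, Assumption~\ref{ass:close} holds for $g_0=g^{(j)}$ once $j$ is large.
We define $g_1$, $\omega$ and $E$ using
\[
\varphi(r)=\delta^{3/2}\,\xi(r/\delta).
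\]
Below, $c$ and $C$ are positive constants which depend only on $d$ and $\xi$, and so do the constants implicit in $O(\cdot)$.
Let $\nu_0$ be the normalized Riemannian measure of $g_0$, and let $\Omega=\{r\leq\Lambda\delta\}\subset B$.

\begin{lemma}\label{lem:estimates}
If $\delta$ is sufficiently small, then the following statements hold:
\begin{enumerate}[(a)]
\item The functions $\varphi$, $\omega$ and $E$ vanish outside $\Omega$, and $\nu_0(\Omega)\leq C\delta^d$.
\item $|\varphi|+|\omega|\leq C\delta^{3/2}$ and $|E|\leq C\delta$.
\item $\int_BE\,d\nu_0\geq c\,\delta^{d+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The statement about supports is clear from the definitions and Lemma~\ref{lem:E}.
By \eqref{einstein}, the function $H$ is decreasing, and $H(\Lambda\delta)>0$ by Assumption~\ref{ass:close}.
Hence $a^2b^q$ is increasing on $(0,\Lambda\delta]$, and it is at most $C\delta^m$ there.
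Together with the lower volume bound, this proves (a).

The support of $\varphi$ has length at most $\Lambda\delta$, and $|\alpha|\leq C\delta^{-1}$ on it.
This gives the bound for $\omega$.
We now evaluate the formula in Lemma~\ref{lem:E}.
The first term is $O(\delta^{3/2})$.
We have $e^{-2\varphi}-1+2\varphi=2\varphi^2+O(\delta^{9/2})$.
Replacing $a^{-2}$ by $(m-1)r^{-2}$ and $\alpha$ by $r^{-1}$ causes an error $O(\delta^2)$.
Thus
\begin{equation}\label{expansion}
E(r)=\delta\,Q(r/\delta)+O(\delta^{3/2})\quad\text{ for }r\in[\Lambda^{-1}\delta,\Lambda\delta],
\end{equation}
and $E$ vanishes for all other values of $r$. This proves (b).

On the same interval, the distribution of $r$ under $\nu_0$ is $\kappa\,(1+O(\delta))\,r^m\,dr$, where $\kappa$ is a dimensional constant divided by $\vol(B,g_0)$.
Assumption~\ref{ass:close} and Bishop's volume comparison theorem give $c\leq\kappa\leq C$.
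From \eqref{expansion} we obtain
\[
\int_BE\,d\nu_0=\kappa\,\delta^{m+2}\int_0^\infty Q(s)\,s^m\,ds+O(\delta^{m+5/2}).
\]
Since $m+2=d+1$, statement (c) follows from Lemma~\ref{lem:hardy}.
\end{proof}

\begin{proposition}\label{prop:entropy}
Let $W=\frac38\,(R_{g_1}-R_{g_0})$.
If $\delta$ is sufficiently small, then $\mu(g_1,W,m)>0$.
\end{proposition}

\begin{proof}
Let $\sigma$ be the normalized Riemannian measure of $g_1$. It is a constant multiple of $e^{2\varphi}\nu_0$.
We define
\[
Z=\int_Be^{3\omega/2}\,d\sigma,\qquad\nu=Z^{-1}e^{3\omega/2}\,\sigma.
\]
By Lemma~\ref{lem:estimates}, we have $\log Z=O(\delta^{d+3/2})$, and the probability measure $\nu$ has the form $e^\theta\nu_0$ with $\theta=O(\delta^{3/2})$.

Let $v>0$ be smooth with $\int_Bv^2\,d\sigma=1$.
We write $v=Z^{-1/2}e^{3\omega/4}\,y$, so that $v^2\sigma=y^2\nu$.
Lemma~\ref{lem:substitution} states that $(-\Delta+W)\,e^{3\omega/4}=\frac38\,E\,e^{3\omega/4}$.
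Integrating by parts, we get
\[
\int_B\big(|\nabla v|^2+Wv^2\big)\,d\sigma=\int_B\big(|\nabla y|^2+\tfrac38\,E\,y^2\big)\,d\nu.
\]
Moreover, $\log v^2=\log y^2+\frac32\,\omega-\log Z$. Therefore,
\[
\int_B\big(|\nabla v|^2+Wv^2-\tfrac m2\,v^2\log v^2\big)\,d\sigma=\int_B\big(|\nabla y|^2-\tfrac m2\,y^2\log y^2+G\,y^2\big)\,d\nu,
\]
where
\[
G=\tfrac38\,E-\tfrac{3m}4\,\omega+\tfrac m2\log Z.
\]
Lemma~\ref{lem:estimates} implies
\[
|G|\leq C\delta,\qquad\int_BG\,d\nu\geq c\,\delta^{d+1}-C\delta^{d+3/2},\qquad\int_BG^2\,d\nu\leq C\delta^{d+2}.
\]
Since $g_1\leq(1+C\delta^{3/2})\,g_0$, Proposition~\ref{prop:aux} applies for small $\delta$. It gives
\[
\mu(g_1,W,m)\geq c\,\delta^{d+1}-C\delta^{d+3/2}-C\delta^{d+2},
\]
which is positive for small $\delta$.
\end{proof}

\section{Proof of Theorem~\ref{thm:einstein}}

We first state the criterion that results from Propositions~\ref{prop:warp} and~\ref{prop:powers}.

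\begin{proposition}\label{prop:criterion}
Let $(B,g_B)$ be a closed connected manifold with $\Ric_{g_B}=\rho\,g_B$, where $\rho>0$.
Suppose that $g_1$ is a metric on $B$ with $g_B\leq g_1\leq\lambda\,g_B$ and
\[
\mu:=\mu\big(g_1,\tfrac38\,(R_{g_1}-R_{g_B}),\rho\big)>0.
\]
Then there are constants $C_0$ and $K_0$ with the following property.
Let $K\geq K_0$, and let $(F,g_F)$ be a closed manifold of dimension $k\geq2$ with $\Ric_{g_F}=\rho\,g_F$.
Let $g_0$ be the product Einstein metric on $B^K\times F$.
Then there is a metric $\hat g$ on $B^K\times F$ such that
\[
g_0\leq\hat g\leq\max\big\{\lambda,e^{8C_0K/(3k)}\big\}\,g_0\quad\text{ and }\quad R_{\hat g}\geq R_{g_0}+\tfrac23\,\mu K.
\]
\end{proposition}

\begin{proof}
On $B^K$, consider the $K$-fold products of $g_B$ and of $g_1$.
For this pair of metrics, the function \eqref{def.W} is the function $W_K$ of Section~\ref{sec:powers}, where $W=\frac38(R_{g_1}-R_{g_B})$.
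Take $U$ from Proposition~\ref{prop:powers} and apply Proposition~\ref{prop:warp} with $\gamma=\frac14\,\mu K$.
\end{proof}

Now let $\varepsilon>0$ be given, and let $d=6$, so that $m=5$.
We choose $\delta$ so small that Proposition~\ref{prop:entropy} applies and $e^{2\varphi}\leq1+\frac\varepsilon2$.
Let $g_B$ be a B\"ohm metric on $B=S^6$ satisfying Assumption~\ref{ass:close}, and let $g_1$ be its deformation \eqref{def.g1}.
The hypotheses of Proposition~\ref{prop:criterion} hold with $\rho=5$ and $\lambda=1+\frac\varepsilon2$.
We fix $\vartheta\in(0,\frac1{12})$ so small that $e^{16C_0\vartheta/3}\leq1+\frac\varepsilon2$.

For a large integer $n$, we put
\[
K=\lfloor\vartheta n\rfloor,\qquad k=n-6K.
\]
Then $K\geq K_0$, $K\geq\frac12\vartheta n$ and $k\geq\frac n2$. In particular, $K/k\leq2\vartheta$.
Let $F$ be the round $k$-sphere with Einstein constant $5$, and let $M=B^K\times F$.
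The product metric $g_0$ on $M$ is Einstein, with $R_{g_0}=5n$.
Proposition~\ref{prop:criterion} provides a metric $\hat g$ on $M$ with
\[
g_0\leq\hat g\leq(1+\tfrac\varepsilon2)\,g_0\quad\text{ and }\quad R_{\hat g}\geq\big(1+\tfrac1{15}\,\mu\vartheta\big)\,R_{g_0}.
\]
Finally, we choose $\eta>0$ such that
\[
(1+\eta)(1+\tfrac\varepsilon2)<1+\varepsilon\quad\text{ and }\quad(1+\eta)^2<1+\tfrac1{15}\,\mu\vartheta.
\]
This choice does not depend on $n$.
The metric $g=(1+\eta)\,\hat g$ has the properties listed in Theorem~\ref{thm:einstein}. \qed

\medskip

To obtain the statement in Remark~\ref{rem:powers}, take $d=5$ or $d=6$ and apply Proposition~\ref{prop:criterion} with $K=K_0$ and $F=B^{N-K_0}$.

\section{Proof of Theorem~\ref{thm:parallel}}

Let $d=5$, and choose $\delta$ so small that Proposition~\ref{prop:entropy} applies.
Let $g_B$ be a B\"ohm metric on $S^5$ satisfying Assumption~\ref{ass:close}, and let $g_1\geq g_B$ be its deformation \eqref{def.g1}.
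We write $W=\frac38(R_{g_1}-R_{g_B})$ and $\mu=\mu(g_1,W,4)>0$.

Let $\lambda_1$ be the lowest eigenvalue of $-\Delta_{g_1}+W$.
Let $v>0$ be the corresponding eigenfunction with $\int v^2\,d\sigma=1$.
Jensen's inequality gives $\int v^2\log v^2\,d\sigma\geq0$, and hence $\lambda_1\geq\mu$.
We put $U=v/\min v$ and choose $\rho>0$ so small that $\rho\log U\leq\frac\mu2$ on $S^5$. Then
\[
-\Delta_{g_1}U+WU=\lambda_1U\geq\rho\,U\log U+\tfrac\mu2\,U.
\]

Given $n\geq7$, let $g_F$ be the round metric on $S^{n-5}$ with Einstein constant $\rho$.
The product metric $g_0=g_B+g_F$ has positive and parallel Ricci tensor.
By Proposition~\ref{prop:warp}, there is a metric $g\geq g_0$ on $S^5\times S^{n-5}$ with $R_g\geq R_{g_0}+\frac43\,\mu$.
Thus $g_0$ is not length extremal. \qed

\appendix

\section{A perturbed logarithmic Sobolev inequality}

\begin{proposition}\label{prop:aux}
For each $d\geq2$ there exists $\varepsilon_d>0$ with the following property.
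Let $(B,g_0)$ be a closed connected manifold of dimension $d$ with $\Ric_{g_0}\geq(d-1)\,g_0$, and let $\nu_0$ be its normalized Riemannian measure.
Suppose that:
\begin{itemize}
\item $g_1$ is a metric with $g_1\leq(1+\varepsilon_d)\,g_0$.
\item $\nu=e^\theta\nu_0$ is a probability measure with $|\theta|\leq\varepsilon_d$.
\item $G$ is a continuous function with $|G|\leq\varepsilon_d$.
\end{itemize}
Then every smooth function $y>0$ with $\int_By^2\,d\nu=1$ satisfies
\[
\int_B\big(|\nabla y|_{g_1}^2-\tfrac{d-1}2\,y^2\log y^2+G\,y^2\big)\,d\nu\geq\int_BG\,d\nu-4d\int_BG^2\,d\nu.
\]
\end{proposition}

\begin{proof}
Under the Ricci curvature bound, every smooth function $z>0$ with $\int_Bz^2\,d\nu_0=1$ satisfies
\[
\int_Bz^2\log z^2\,d\nu_0\leq\tfrac2d\int_B|\nabla z|_{g_0}^2\,d\nu_0,\qquad1-\Big(\int_Bz\,d\nu_0\Big)^2\leq\tfrac1d\int_B|\nabla z|_{g_0}^2\,d\nu_0.
\]
These are the logarithmic Sobolev inequality of Bakry and \'Emery \cite{BE} and Lichnerowicz's eigenvalue estimate; see also \cite{BGL}.
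By the perturbation lemma of Holley and Stroock \cite{HS,BGL}, both inequalities remain true for $\nu$ if their constants are multiplied by $e^{\sup\theta-\inf\theta}$.

Let $\kappa=(1+\varepsilon_d)\,e^{2\varepsilon_d}$.
We choose $\varepsilon_d\leq\frac1{8d}$ so small that $\frac{d-1}d\,\kappa\leq1-\frac1{2d}$. Then $\kappa\leq d$.
Put $D=\int_B|\nabla y|_{g_1}^2\,d\nu$, and write $y=\bar y+y_1$, where $\bar y=\int_By\,d\nu$.
With $\|\cdot\|$ denoting the norm of $L^2(\nu)$, we obtain
\[
\int_By^2\log y^2\,d\nu\leq\tfrac{2\kappa}d\,D\quad\text{ and }\quad\|y_1\|^2\leq\tfrac\kappa d\,D\leq D.
\]
It follows that
\[
D-\tfrac{d-1}2\int_By^2\log y^2\,d\nu\geq\tfrac1{2d}\,\|y_1\|^2.
\]
Since $\bar y^2+\|y_1\|^2=1$, we also have
\begin{align*}
\int_BG\,y^2\,d\nu
&=(1-\|y_1\|^2)\int_BG\,d\nu+2\bar y\int_BG\,y_1\,d\nu+\int_BG\,y_1^2\,d\nu\\
&\geq\int_BG\,d\nu-2\,\|G\|\,\|y_1\|-\tfrac1{4d}\,\|y_1\|^2.
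\end{align*}
We add the last two estimates and use $\frac1{4d}\,\|y_1\|^2-2\,\|G\|\,\|y_1\|\geq-4d\,\|G\|^2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BE} D.~Bakry and M.~\'Emery, \emph{Diffusions hypercontractives}, S\'eminaire de probabilit\'es XIX, Lecture Notes in Math. 1123, Springer, 1985, 177--206.

\bibitem{BGL} D.~Bakry, I.~Gentil, and M.~Ledoux, \emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.

\bibitem{BG} R.~G.~Bettiol and M.~J.~Goodman, \emph{Extremality and rigidity for scalar curvature in dimension four}, arXiv:2205.00543.

\bibitem{Bohm} C.~B\"ohm, \emph{Inhomogeneous Einstein metrics on low-dimensional spheres and other low-dimensional spaces}, Invent. Math. 134 (1998), 145--176.

\bibitem{FCS} D.~Fischer-Colbrie and R.~Schoen, \emph{The structure of complete stable minimal surfaces in 3-manifolds of nonnegative scalar curvature}, Comm. Pure Appl. Math. 33 (1980), 199--211.

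\bibitem{GHP} G.~W.~Gibbons, S.~A.~Hartnoll, and C.~N.~Pope, \emph{Bohm and Einstein-Sasaki metrics, black holes, and cosmological event horizons}, Phys. Rev. D 67 (2003), 084024.

\bibitem{Goette} S.~Goette, \emph{Scalar curvature estimates by parallel alternating torsion}, arXiv:0709.4586.

\bibitem{GS1} S.~Goette and U.~Semmelmann, \emph{Spin$^c$ structures and scalar curvature estimates}, Ann. Global Anal. Geom. 20 (2001), 301--324.

\bibitem{GS2} S.~Goette and U.~Semmelmann, \emph{Scalar curvature estimates for compact symmetric spaces}, Differential Geom. Appl. 16 (2002), 65--78.

\bibitem{Gromov96} M.~Gromov, \emph{Positive curvature, macroscopic dimension, spectral gaps and higher signatures}, Functional analysis on the eve of the 21st century, Progr. Math. 132, Birkh\"auser, 1996, 1--213.

\bibitem{Gromov-dozen} M.~Gromov, \emph{A dozen problems, questions and conjectures about positive scalar curvature}, arXiv:1710.05946.

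\bibitem{Gromov-101} M.~Gromov, \emph{101 questions and problems around scalar curvature}, preprint, 2017.

\bibitem{GL} M.~Gromov and H.~B.~Lawson, \emph{Positive scalar curvature and the Dirac operator on complete Riemannian manifolds}, Publ. Math. IH\'ES 58 (1983), 83--196.

\bibitem{Gross} L.~Gross, \emph{Logarithmic Sobolev inequalities}, Amer. J. Math. 97 (1975), 1061--1083.

\bibitem{HHS} S.~Hall, R.~Haslhofer, and M.~Siepmann, \emph{The stability inequality for Ricci-flat cones}, arXiv:1111.4981.

\bibitem{HS} R.~Holley and D.~Stroock, \emph{Logarithmic Sobolev inequalities and stochastic Ising models}, J. Stat. Phys. 46 (1987), 1159--1194.

\bibitem{Kroencke} K.~Kr\"oncke, \emph{Stable and unstable Einstein warped products}, arXiv:1507.01782.

\bibitem{Llarull} M.~Llarull, \emph{Sharp estimates and the Dirac operator}, Math. Ann. 310 (1998), 55--71.

\bibitem{MinOo} M.~Min-Oo, \emph{Scalar curvature rigidity of certain symmetric spaces}, Geometry, topology, and dynamics, CRM Proc. Lecture Notes 15, Amer. Math. Soc., 1998, 127--136.

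\bibitem{NW} J.~Nienhaus and M.~Wink, \emph{Einstein metrics on the ten-sphere}, arXiv:2303.04832.

\bibitem{Perelman} G.~Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{Stolz} S.~Stolz, \emph{Simply connected manifolds of positive scalar curvature}, Ann. of Math. 136 (1992), 511--540.

\bibitem{Verger} G.~Verger, \emph{Instability of B\"ohm's Einstein metrics}, arXiv:2608.25865.

\bibitem{Sym} \emph{Scalar curvature rigidity for compact symmetric spaces}, preprint, arXiv:2612.31341.

\end{thebibliography}

\end{document}
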